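\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\QI}{\mathrm{QI}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\lf}[1]{\langle #1\rangle}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eps}{\varepsilon}

\title{Quasi-isometries and Asymptotic Cones of Thompson's Group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the group of all monotone quasi-isometries of the binary tree embeds in the quasi-isometry group of Thompson's group $F$. It is a split quotient of the group of quasi-isometries which respect the cosets of point stabilizers, and quasi-isometries of this kind distinguish the groups $F_n$ from one another. We also determine the topology of the asymptotic cones of $F$, of $T$ and of every $F_n$. All of them are homeomorphic to the Hilbert space of density $2^{\aleph_0}$.
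\end{abstract}

\maketitle

\section*{Introduction}

Thompson's groups $F\subset T\subset V$ are among the most familiar finitely presented groups; we refer to Cannon, Floyd and Parry \cite{cfp} for their basic theory. Their large-scale geometry is only partly understood. The word metrics of $F$ and $T$ can be estimated from tree pair diagrams \cite{bcs,bcst}, and both groups have quadratic Dehn function \cite{guba,migliorini}. But the quasi-isometry group $\QI(F)$ has not been determined. Nor is it known whether $F$ is quasi-isometric to $T$, to its $n$-ary analogues $F_n$ or, as Bridson asked (see \cite{burillo}), to $F\times\Z$.

Burillo, Cleary and R\"over \cite{bcr} described the commensurator of $F$ as a countable group of piecewise linear maps and proved that it injects into $\QI(F)$. We show that piecewise linearity is not needed. \emph{Every} quasi-isometry of the binary tree which is monotone on the boundary acts on $F$, and this gives an embedding of the group of all of them into $\QI(F)$. There are parallel embeddings for $T$ and $V$.

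These maps, like commensurations, respect the cosets of the stabilizers of dyadic points. We prove a converse, in the spirit of the pattern rigidity of Schwartz \cite{schwartz}: every quasi-isometry of $F$ which respects these cosets permutes them by a monotone quasi-isometry of the tree. The result resembles Farb and Mosher's description of the quasi-isometries of solvable Baumslag--Solitar groups \cite{farbmosher}. We also settle the three classification questions above, in the negative, for quasi-isometries which respect cosets.

The classical way of proving that a pattern is respected automatically is to recognize it in the topology of an asymptotic cone, as Kleiner and Leeb do \cite{kleinerleeb}. Burillo \cite{burillo} proved that $F$ has infinite-dimensional cones, and the cones of $F$ and $T$ are simply connected by \cite{guba,migliorini} and a theorem of Papasoglu \cite{papasoglu}. We determine them completely as topological spaces. \emph{Every asymptotic cone of $F$, $T$ or $F_n$ is homeomorphic to the Hilbert space of density $2^{\aleph_0}$.} So the homeomorphism type depends neither on the ultrafilter nor on the scaling, and it is the same for $F$, $T$, $F_n$, $F\times\Z$ and $F\times F$. We know of no earlier example of a finitely generated group whose cones are infinite-dimensional manifolds.

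We do not prove that every quasi-isometry of $F$ respects the cosets, and the three classification questions remain open for arbitrary quasi-isometries. Our result on cones shows that the topological type of the cones cannot decide them.

Section~\ref{sec:def} fixes the language. Section~\ref{sec:qs} constructs the quasi-isometries, and Section~\ref{sec:pattern} contains the rigidity and classification results. Section~\ref{sec:cone}, which depends only on Section~\ref{sec:def}, treats the asymptotic cones.

\section{Definitions}\label{sec:def}

Let $C=\{0,1\}^{\mathbb N}$, ordered lexicographically. Finite binary words are the vertices of the binary tree. We write $\rho$ for its path metric, $u\wedge v$ for the longest common prefix, and $[w]\subset C$ for the \emph{cylinder} of sequences starting with $w$. A word $w$ also names the \emph{gap} between $w01^\infty$ and $w10^\infty$, that is, the dyadic rational $0.w1$. In the cyclic order of $C$ there is one more gap, between $1^\infty$ and $0^\infty$, which we call $\infty$.

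Let $G$ be one of $F$, $T$ and $V$. A \emph{piece} is a nonempty clopen subset of $C$, required to be an interval if $G=F$ and an arc if $G=T$. Arcs come with their linear order, so for $T$ the whole of $C$ counts as a piece once for each gap at which it can be cut open. A \emph{division} of a piece is an ordered partition into two pieces, the first of which must be an initial segment if $G\ne V$.

A \emph{chart} on a piece $U$ is a homeomorphism $A\colon C\to U$ given by finitely many prefix replacements, and increasing if $G\neq V$. Thus $G$ is the set of charts onto $C$. The \emph{nodes} of $A$ are the charts $A_w(\xi)=A(w\xi)$, and $|w|$ is the \emph{depth} of $A_w$ in $A$. We call $A_0$ and $A_1$ the \emph{children} of $A$ and write $A=A_0*A_1$. Any two charts on the parts of a division can be merged in this way. The nodes of the identity are the \emph{standard} charts.

Every piece $U$ has a \emph{canonical division} $(U_0,U_1)$. If $U$ is an arc with the gap $\infty$ in its interior, we cut there. Otherwise $U_i=U\cap[ui]$, where $u$ is the longest common prefix of the points of $U$. Repeated canonical division ends in cylinders. Hence there are unique \emph{canonical} charts $\kappa(U)$ on the pieces such that $\kappa(U)=\kappa(U_0)*\kappa(U_1)$ and $\kappa[w]$ is standard.

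We denote by $a$ the generator of $F$ which replaces the prefixes $0,10,11$ by $00,01,1$. For every chart $A$ and $k\geq 0$,
\begin{equation}\label{comb}
Aa^k=A_{0^{k+1}}*\bigl(A_{0^k1}*(A_{0^{k-1}1}*(\cdots*A_1))\bigr).
\end{equation}

A \emph{forest} is a finite set of charts, its \emph{members}, whose pieces partition $C$. The set of all nodes of the members of a forest $x$ is written $\cN(x)$. A set of charts is of the form $\cN(x)$ exactly when it is closed under taking children, it differs from $\cN(1)$ by a finite set, and any two of its elements are nodes of a common forest. The members are then its maximal elements. In particular, finitely many forests have a \emph{common refinement}, whose nodes are their common nodes.

Let $\cX$ be the graph whose vertices are the forests, with an edge when one member is replaced by its two children. This is the one-skeleton of the complex of Stein and Farley \cite{stein,farley}. It is locally finite, and $G$ acts on it from the left. An edge removes exactly one node, so the path metric is
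\[
d(x,y)=|\cN(x)\,\triangle\,\cN(y)|.
\]
We identify $G$ with the set of forests with one member. For $f,g\in G$ we put $\delta(f,g)=d(f,g)/2$. This is the number of nodes of $f$ which are not nodes of $g$, or equivalently the number of carets in a tree of the reduced diagram of $f^{-1}g$. It is a proper left-invariant metric on $G$. For $F$ and $T$ it is bi-Lipschitz equivalent to the word metric \cite{bcs,bcst}.

Finally, let $\QS_V$ be the group of homeomorphisms of $C$ induced by quasi-isometries of the binary tree. These are the quasisymmetric homeomorphisms of $C$, and they form a copy of the quasi-isometry group of the tree. Let $\QS_T$ and $\QS_F$ be the subgroups which preserve or reverse the cyclic order and the linear order, respectively.

\section{Quasisymmetries as Quasi-isometries}\label{sec:qs}

\begin{thm}\label{embed}
Let $G$ be $F$, $T$ or $V$. The group $\QS_G$ acts on $G$ by bi-Lipschitz bijections, and the resulting homomorphism $\QS_G\to\QI(G)$ is injective.
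\end{thm}

A quasisymmetry does not take charts to charts, because it destroys the standard structure at all small scales. The idea is to replace $G$ by a space of finite objects in which the small scales do not appear.

A \emph{bracketing} of a piece $U$ is either the symbol $\lf U$, called a \emph{leaf}, or a pair $(X,Y)$ of bracketings of the two parts of some division of $U$. The definition is inductive, so bracketings are finite expressions. The \emph{children} of $(X,Y)$ are $X$ and $Y$, and those of $\lf U$ are $\lf{U_0}$ and $\lf{U_1}$. We define a graph $\cY$ exactly as we defined $\cX$, with bracketings in place of charts.

In both graphs we also speak of distances between forests which partition a single piece. A path of such forests extends to a path in the full graph by keeping all other members fixed. So a map $\Theta$ on charts or bracketings gives a Lipschitz map of the graphs as soon as it has the following property: the distance from $\{\Theta(A)\}$ to the set of images of the two children of $A$ is bounded independently of $A$.

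\begin{prop}\label{model}
There is a bijection $\Lambda$ from bracketings to charts which preserves pieces and induces a bi-Lipschitz bijection from the vertices of $\cY$ to those of $\cX$.
\end{prop}

\begin{proof}
For a piece $U$ and $k\ge0$ put
\[
R_k(U)=\bigl(\kappa(U_0)a^k\bigr)*\kappa(U_1).
\]
These charts are distinct, $R_0(U)=\kappa(U)$, and consecutive ones are at distance at most $6$. Call $R_k(U)$ \emph{special} if $k\geq1$. The left child of a special chart is not canonical. By \eqref{comb}, every node of positive depth in $R_k(U)$ has a canonical left child. Hence no such node is special.

Let $\theta$ send each $R_k(U)$ to $R_{k+1}(U)$ and fix all other charts. It is a bijection from the charts on $U$ to the non-canonical charts on $U$. Define
\[
\Lambda\lf U=\kappa(U),\qquad \Lambda(X,Y)=\theta(\Lambda X*\Lambda Y).
\]
By induction $\Lambda$ is injective. It is Lipschitz, since $\theta$ moves each chart by at most $6$.

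For a chart $A$ on $U$, put $\red A=\lf U$ if $A$ is canonical, and $\red A=(\red A_0,\red A_1)$ otherwise. In both cases the children of $\red A$ are $\red A_0$ and $\red A_1$, so $\red$ does not increase distances. If no node of $A$ is special, then $\Lambda(\red A)=A$ by induction. It follows that for $k\ge1$
\begin{equation}\label{special}
R_k(U)=\Lambda\bigl(\red(\kappa(U_0)a^{k-1}),\,\lf{U_1}\bigr).
\end{equation}
A chart which is neither canonical nor special is fixed by $\theta$, so it is in the image of $\Lambda$ if its children are. All sufficiently deep nodes of a chart are canonical. Therefore $\Lambda$ is onto.

It remains to compare $\Lambda^{-1}A$ with $\{\Lambda^{-1}A_0,\Lambda^{-1}A_1\}$. If $A$ is not special, the latter is the set of children of the former. If $A=R_k(U)$ is special, the latter is $\{\red(\kappa(U_0)a^k),\lf{U_1}\}$. The charts $\kappa(U_0)a^{k-1}$ and $\kappa(U_0)a^k$ are at distance $4$, so by \eqref{special} the distance in question is at most $5$.
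\end{proof}

An element $h\in\QS_G$ takes pieces to pieces. We let it act on bracketings by $h\lf U=\lf{hU}$ and $h(X,Y)=(hX,hY)$, exchanging the two entries when $G\ne V$ and $h$ reverses the order. This is a group action.

\begin{lemma}\label{lipschitz}
Every $h\in\QS_G$ acts on $\cY$ by a Lipschitz map.
\end{lemma}

\begin{proof}
We have to bound the distance from $\{\lf{hU}\}$ to $\{\lf{hU_0},\lf{hU_1}\}$. Let $\varphi$ be a quasi-isometry of the tree inducing $h$. Quasi-isometries of trees coarsely preserve medians, so there is an integer $c$ with
\[
\rho\bigl(h\xi\wedge h\eta,\varphi(\xi\wedge\eta)\bigr)\le c\qquad\text{for all distinct }\xi,\eta\in C.
\]

Suppose first that neither $U$ nor $hU$ is an arc with $\infty$ in its interior. Let $v$ be the longest common prefix of $hU$. All pairs $\xi\in U_0$, $\eta\in U_1$ have the same $\xi\wedge\eta$. Some such pair has $h\xi\wedge h\eta=v$, since otherwise $hU$ would lie in $[v0]$ or in $[v1]$. Hence $|h\xi\wedge h\eta|\leq|v|+2c$ for all these pairs. The cylinders of length $|v|+2c+1$ therefore cut $hU$ into at most $2^{2c+1}$ pieces $W_j$, each lying in $hU_0$ or in $hU_1$.

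In the remaining case $G=T$, and $U$ has $\infty$ or $h^{-1}(\infty)$ in its interior. The canonical division of $U$ is then made at $\infty$ or at a prefix of $h^{-1}(\infty)$. Choose $m\geq 1$, depending only on $h$, such that the images of these finitely many gaps are ends of cylinders of length $m$. These cylinders cut $hU$ into at most $2^m+1$ arcs $W_j$, each lying in $hU_0$ or in $hU_1$.

In both cases, if a piece is a union of two or more of the $W_j$, then both parts of its canonical division are unions of the $W_j$. So both forests split into $\{\lf{W_j}\}_j$ in a bounded number of steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{embed}]
Let $h$ act on $G$ by $\Lambda h\Lambda^{-1}$. By Proposition~\ref{model} and Lemma~\ref{lipschitz}, this bijection and its inverse are Lipschitz for $\delta$. Since $\delta$ is proper and left-invariant, they are Lipschitz for the word metric as well.

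If $h\neq1$, choose a cylinder $Q$ disjoint from $hQ$. For a vertex of $\cY$, count the leaves $\lf U$ with $U\subset Q$ which occur in its members. This count changes by at most $2$ along an edge. For each $k$ there is a bracketing $X$ of $C$ with $k$ leaves inside $Q$ and at most two others. The count is at least $k$ for $X$ and at most $2$ for $hX$. So $h$ is not at bounded distance from the identity.
\end{proof}

For every set $S$ of positive integers, the map which acts as $a$ inside the cylinders $[1^k0]$ with $k\in S$, and trivially elsewhere, belongs to $\QS_F$. Also, $\mathrm{PGL}_2(\mathbb Q)$ commensurates the modular group. It therefore acts by quasi-isometries on the tree dual to the Farey tessellation, respecting the cyclic order of the ends. We obtain the following.

\begin{corol}
The commensurator of $F$ has index $2^{\aleph_0}$ in $\QI(F)$. The group $\QI(T)$ contains $\mathrm{PGL}_2(\mathbb Q)$, and $\QI(V)$ contains the quasi-isometry group of a non-abelian free group.
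\end{corol}

\section{Quasi-isometries Respecting Point Stabilizers}\label{sec:pattern}

We equip each of our groups with a family $\cP$ of left cosets, indexed by points $v$.
\begin{itemize}
\item In $F$ let $P_v=\{g: g(1/2)=v\}$ for $v$ dyadic. These are the cosets of a subgroup isomorphic to $F\times F$.
\item In $F_n$, acting on $[0,1]$, let $P_v=\{g:g(j/n)=v\text{ for some }0<j<n\}$ for $v\in\Z[1/n]\cap(0,1)$. The index $j$ is determined by the orbit of $v$.
\item In $T$ let $P_v=\{g:g(\infty)=v\}$ for every gap $v$.
\item In $F\times\Z$ take the sets $P_v\times\Z$.
\end{itemize}
A quasi-isometry $\Phi$ between two of these groups \emph{respects} $\cP$ if there is a constant $K$ such that each $\Phi(P)$ is within Hausdorff distance $K$ of a coset of the target family, and every coset of that family arises in this way. The classes of such self-maps of $F$ form a subgroup $\QI(F,\cP)$ of $\QI(F)$.

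If $u\neq v$, then $g^{-1}(u)$ takes infinitely many values for $g\in P_v$, so $P_v$ is not in a bounded neighborhood of $P_u$. Hence $\Phi$ induces a bijection $h$ of the index sets, with $\Phi(P_v)$ near $P_{hv}$. The distances from $g$ to $P_v$ and from $\Phi(g)$ to $P_{hv}$ bound each other linearly, with constants independent of $g$ and $v$.

\begin{thm}\label{rigid}
The bijection induced by an element of $\QI(F,\cP)$ is the action on gaps of an element of $\QS_F$. The resulting homomorphism $\QI(F,\cP)\to\QS_F$ is split by the embedding of Theorem~\ref{embed}. Thus
\[
\QI(F,\cP)=N\rtimes\QS_F,
\]
where $N$ consists of the classes of quasi-isometries which move every $P_v$ a uniformly bounded distance.
\end{thm}

\begin{thm}\label{classify}
No quasi-isometry from $T$ or from $F\times\Z$ to $F$ respects $\cP$. There is a quasi-isometry $F_n\to F_m$ respecting $\cP$ only if $n=m$.
\end{thm}

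Let $g$ be in $F$ or $T$. The \emph{node of $g$ at the gap $v$} is the node whose children are separated by $v$, and we write $d_v(g)$ for its depth. If $g\in T$ and $v=g(\infty)$ there is no such node, and we put $d_v(g)=0$. The nodes of $f$ which are not nodes of $g$ form a rooted subtree with $\delta(f,g)$ vertices. This gives the following facts.
\begin{enumerate}
\item A node of $f$ of depth at least $\delta(f,g)$ is a node of $g$.
\item $|d_v(f)-d_v(g)|\le\delta(f,g)$.
\item $d_v(g)\le\delta(g,P_v)\le d_v(g)+1$.
\end{enumerate}
For the last inequality, split the node at $v$ and its ancestors, and merge the resulting forest into an element of $P_v$. By (3), the numbers $d_v(g)$ and $d_{hv}(\Phi g)$ bound each other linearly.

\begin{lemma}\label{between}
Let $G$ be $F$ or $T$, and let $\Phi\colon G\to F$ respect $\cP$. If $hy$ lies between $hx$ and $hz$, then $G=F$ and $y$ lies between $x$ and $z$.
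\end{lemma}

\begin{proof}
Suppose not. The group $F$ is transitive on increasing triples of gaps, and $T$ on cyclically ordered ones. So for every $R$ there is $g\in P_y$ such that $d_x(g)\geq R$ and the node at $z$ is a child of the node at $x$.

The element $\Phi(g)$ is at bounded distance from some $A*B\in P_{hy}$. The gaps $hx$ and $hz$ lie on different sides of $hy$, say in $A$ and $B$ respectively. Multiplying $B$ on the right by one generator of $F$ at a time, we reach an element with $d_{hz}=1$ without changing $d_{hx}$.

Apply a quasi-inverse of $\Phi$. We obtain a sequence in $G$ which starts at $g$, has steps at most $c$, satisfies $d_x\ge R/c-c$ throughout, and ends with $d_z\le c$. Here $c$ does not depend on $R$. For large $R$, fact (1) shows that the node at $x$ never changes along the sequence. Hence $d_z>d_x$ at its end, a contradiction.
\end{proof}

\begin{lemma}\label{tree}
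If $\Phi\colon F\to F$ respects $\cP$, then $h$ is a quasi-isometry of the binary tree.
\end{lemma}

\begin{proof}
Put $e(x,y)=|x|-|x\wedge y|$, so that $\rho(x,y)=e(x,y)+e(y,x)$. We show that $e(x,y)$ measures how deep $x$ can be kept on the way from $1$ to $P_y$.

First, every sequence from $1$ to $P_y$ with steps at most $c$ has a term with $d_x\le e(x,y)+c$. Indeed, take the longest initial part of the sequence in which $\kappa[x\wedge y]$ is always a node. In its last term this node has depth at most $c$, either by (1) or because that term lies in $P_y$.

Second, there is a sequence from $1$ to $P_y$ with steps at most $3$ on which $d_x\geq e(x,y)$. For a prefix $u$ of $y$, split the standard nodes $\kappa[w]$ for all prefixes $w$ of $u$, including $u$. List the resulting members from left to right as $A^1,\dots,A^p,B^q,\dots,B^1$, with the gap $u$ between $A^p$ and $B^q$. Put
\[
g_u=\bigl(((A^1*A^2)*\cdots)*A^p\bigr)*\bigl(B^q*(\cdots*(B^2*B^1))\bigr).
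\]
Then $g_\varnothing=1$ and $g_y\in P_y$, consecutive terms satisfy $\delta\le3$, and $d_x(g_u)\ge e(x,u)\ge e(x,y)$.

The image of this sequence under $\Phi$ has bounded steps and runs from near $1$ to near $P_{hy}$. The first observation, applied to $hx$ and $hy$, now gives $e(x,y)\le L\,e(hx,hy)+L$ with $L$ depending only on $\Phi$. The same argument applies to a quasi-inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By Lemma~\ref{between}, $h$ is a monotone bijection of the gaps, so it comes from a monotone homeomorphism of $C$. A sequence of words converges to $\xi\in C$ in the tree exactly when the points adjacent to the corresponding gaps converge to $\xi$. So this homeomorphism is the boundary map of the quasi-isometry of Lemma~\ref{tree}, and it belongs to $\QS_F$.

Conversely, let $h\in\QS_F$. The Lipschitz map $\Lambda h\Lambda^{-1}$ of $\cX$ takes a forest with pieces $U^j$ to a forest with pieces $hU^j$. An element of $P_v$ is adjacent to a forest in which $v$ separates two members. Its image is therefore at bounded distance from a forest in which $hv$ separates two members, and so has bounded $d_{hv}$. The same holds for $h^{-1}$. Hence $\Lambda h\Lambda^{-1}$ respects $\cP$ and induces $h$.
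\end{proof}

\begin{proof}[Proof of Theorem~\ref{classify}]
The case of $T$ is contained in Lemma~\ref{between}.

Let $\Phi\colon F\times\Z\to F$ respect $\cP$. Put $g_t=\Phi(1,t)$, and let $c$ bound $\delta(g_t,g_{t+1})$. The distance from $(1,t)$ to a coset of the family does not depend on $t$. So if $d_v(g_t)\le c$ for some $t$, then $d_v(g_0)$ is bounded in terms of $\Phi$ alone. This holds only for a finite set $W$ of gaps. By (1), the node at any $v\notin W$ is the same in all the $g_t$. Thus $\delta(g_0,g_t)\le|W|$ for all $t$, which is impossible.

Now let $\Phi\colon F_n\to F_m$ respect $\cP$. The group $F_n$ has $n-1$ orbits on $\Z[1/n]\cap(0,1)$, represented by the points $j/n$. Each orbit is dense, and $F_n$ is transitive on increasing tuples whose entries lie in prescribed orbits \cite{bieristrebel}.

A ball in $F_n$ moves the points $j/n$ to only finitely many places. So there is a finite set $W$ such that $\Phi(g)\in P_{hv}$ implies $v\in g(W)$. The element $\Phi(g)$ lies in one coset for each of the $m-1$ orbits of $F_m$. Hence $h(gW)$ meets all these orbits, for every $g\in F_n$.

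Color each point $v$ by the $F_m$-orbit of $hv$. A finite union of nowhere dense sets is nowhere dense. So by passing to a subinterval $n-1$ times, we find an interval in which each $F_n$-orbit has a dense monochromatic subset. By transitivity, some $g$ maps $W$ into the union of these $n-1$ subsets. Then $h(gW)$ meets at most $n-1$ orbits, and $m\le n$. By symmetry $m=n$.
\end{proof}

\section{The Asymptotic Cones}\label{sec:cone}

Write $\cont=2^{\aleph_0}$, and let $\ell^2(\cont)$ be the Hilbert space of density $\cont$.

\begin{thm}\label{hilbert}
Every asymptotic cone of $F$, of $T$, or of $F_n$ for $n\geq 2$, is homeomorphic to $\ell^2(\cont)$.
\end{thm}

We verify the conditions of the following characterization. Recall that a family of subsets is \emph{discrete} if each point has a neighborhood meeting at most one of them.

\begin{thm}[Toru\'nczyk \cite{tor1,tor2}]\label{torunczyk}
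Let $X$ be a completely metrizable absolute retract of density at most $\cont$. Suppose that the following hold for every open cover $\mathcal U$ of $X$.
\begin{enumerate}
\item[(a)] For each $m$, every family of $\cont$ continuous maps $[0,1]^m\to X$ is $\mathcal U$-close to one whose images form a discrete family.
\item[(b)] Every sequence of continuous maps to $X$ from finite-dimensional simplicial complexes, each with at most $\cont$ vertices, is $\mathcal U$-close to one whose images form a locally finite family.
\end{enumerate}
Then $X$ is homeomorphic to $\ell^2(\cont)$.
\end{thm}

The strategy is to build continuous maps into the cone from a supply of contractible sets, each consisting of all the ways of merging a forest into a group element. These sets serve first to extend maps, and then to separate them.

Until the last paragraph of the proof, $G$ is $F$ or $T$. Fix an ultrafilter $\omega$ and scaling constants $s_i$ tending to infinity along $\omega$. Let $\cC$ be the asymptotic cone of $(G,\delta)$, with metric again denoted by $\delta$. By homogeneity we may base it at $1$. It is complete and has at most $\cont$ points. We fix a representing sequence for each of its points.

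For a forest $x$, let $D(x)$ be the set of $g\in G$ which have all members of $x$ as nodes. A sequence of forests $x=(x_i)$ is \emph{admissible} if $d(1,x_i)=O(s_i)$. Its \emph{hull} $H(x)\subset\cC$ is the set of points which can be represented by a sequence $g_i\in D(x_i)$.

\begin{lemma}\label{contract}
The hull of an admissible sequence is contractible.
\end{lemma}

\begin{proof}
Consider a single forest $x$, with $n$ members. Number their left ends $0,\dots,n-1$, starting from the gap $\infty$. A \emph{block} is a set of integers of the form $[b2^j,(b+1)2^j)$ which meets $[0,n)$, with $j\le\lceil\log_2 n\rceil$.

Let $y$ be a forest with $\cN(y)\supset\cN(x)$. We merge it into an element $\beta(y)\in D(x)$ in a balanced way. For each block $J$ containing the left end of a member of $y$, define a chart $\beta_J(y)$ as follows. If $J$ is a single integer, it is that member. Otherwise it is $\beta_{J'}(y)*\beta_{J''}(y)$, where $J'$ and $J''$ are the halves of $J$ and an undefined factor is omitted. Let $\beta(y)$ be the chart of the largest block.

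Let $y'$ be another such forest, with $d(y,y')=k$. At most $3k$ charts are members of just one of $y$ and $y'$. If $J$ contains none of their left ends, then $\beta_J(y)=\beta_J(y')$. For every integer $r\geq 0$, at most $3k(r+1)$ blocks of size at most $2^r$ contain one of these left ends. There are at most $2^{-r}n+\log_2n+1$ larger blocks. Finally, at most $k$ nodes of $y$ are not nodes of $y'$. Hence
\begin{equation}\label{modulus}
\delta(\beta(y),\beta(y'))\le(3r+4)\,d(y,y')+2^{-r}n+\log_2n+1 .
\end{equation}

Fix a linear order on all charts in which a chart comes earlier if its piece has larger Lebesgue measure. An element $g\in D(x)$ has $n-1$ nodes outside $\cN(x)$. Let $g(j)$ be the forest obtained by splitting the first $j$ of them. Then $g(0)=g$, $g(n-1)=x$ and $d(g(j),g(j'))=|j-j'|$.

Suppose that $g,g'\in D(x)$ and $\delta(g,g')=k$. Among the common nodes of $g$ and $g'$ outside $\cN(x)$, those which survive in $g(j)$ and those which survive in $g'(j)$ are two final segments of one ordered set. Their sizes differ by at most $k$. Counting the nodes which are not common as well, we get $d(g(j),g'(j))\le3k$.

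Apply this to each $x_i$, which has $n_i=O(s_i)$ members, and put $\nu=\lim_\omega n_i/s_i$. For $p\in H(x)$ represented by $g_i\in D(x_i)$ and $t\in[0,1]$, let $p(t)$ be the point represented by $\beta(g_i(\lfloor t(n_i-1)\rfloor))$. By \eqref{modulus},
\[
\delta(p(t),p'(t'))\le(3r+4)\bigl(3\delta(p,p')+\nu|t-t'|\bigr)+2^{-r}\nu
\]
for every $r$. So $p(t)$ is well defined and continuous in $(p,t)$. It lies in $H(x)$, equals $p$ for $t=0$, and does not depend on $p$ for $t=1$.
\end{proof}

Simplicial complexes in the following arguments carry the weak topology. Refining a forest enlarges its hull, so induction over skeleta gives the next statement.

\begin{corol}\label{carrier}
Assign an admissible sequence $x_w$ to each vertex $w$ of a simplicial complex $K$. For a simplex $\sigma$, let $x_\sigma$ be the termwise common refinement of the sequences at its vertices. Then there is a continuous map $K\to\cC$ taking each $\sigma$ into $H(x_\sigma)$.
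\end{corol}

The size of a common refinement grows with the number of forests refined. To obtain bounds which do not depend on the dimension, we take a vote on each node.

\begin{prop}\label{ar}
The cone $\cC$ is an absolute retract.
\end{prop}

\begin{proof}
Let $E$ be a nonempty closed subset of a metric space $Y$, and let $f\colon E\to\cC$ be continuous. We extend $f$ to $Y$. As in Dugundji \cite{dugundji}, take a locally finite partition of unity $(\lambda_j)$ on $Y\setminus E$ and points $e_j\in E$ such that $\mathrm{dist}(y,e_j)\le4\,\mathrm{dist}(y,E)$ whenever $\lambda_j(y)>0$. Put $p_j=f(e_j)$.

Fix $y\notin E$ and an index $i$. The \emph{weight at $y$} of a chart is the sum of the $\lambda_j(y)$ over those $j$ for which it is a node of the $i$-th term of $p_j$. Any two charts of weight greater than $3/4$ are nodes of a common element of $G$. So these charts are the nodes of a forest. As $i$ varies we obtain an admissible sequence $x(y)$.

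Choose a locally finite open cover of $Y\setminus E$ such that $\sum_j|\lambda_j(y)-\lambda_j(y')|<1/10$ whenever $y$ and $y'$ lie in a common member. Pick a point $y_O$ in each member $O$. Apply Corollary~\ref{carrier} to the nerve, with $x_O=x(y_O)$, and compose with a canonical map from $Y\setminus E$ to the nerve. This defines $f$ continuously on $Y\setminus E$.

A chart of weight greater than $9/10$ at $y$ is a node of $x_O$ for every $O$ containing $y$. Hence $f(y)$ has a representative whose terms have all such charts as nodes. Suppose $\lambda_k(y)>0$. At each index $i$, the sum of $1-\text{weight}$ over the nodes of $p_k$ equals $\sum_j\lambda_j(y)\delta(p_k,p_j)$. By Markov's inequality, after rescaling and passing to the limit,
\[
\delta(f(y),p_k)\le10\sum_j\lambda_j(y)\,\delta(p_k,p_j).
\]
As $y$ tends to a point $e\in E$, all the $p_j$ with $\lambda_j(y)>0$ tend uniformly to $f(e)$. So the extension is continuous.
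\end{proof}

To separate maps from one another we mark them. Put $r_i=\lfloor\sqrt{s_i}\rfloor$, and for $\gamma\in C$ let $\gamma_i$ be its prefix of length $r_i$. A word has \emph{color} $\gamma_i$ if it has the form $u\gamma_i10^j$ with $j\geq 0$. At a given index $i$, a word has at most one color. For $p\in\cC$ represented by $(g_i)$, put
\[
\mu_\gamma(p)=\lim_\omega\frac1{s_i}\,\bigl|\{w\text{ of color }\gamma_i:\ \kappa[w]\notin\cN(g_i)\}\bigr| .
\]
Each $\mu_\gamma$ is a well-defined $1$-Lipschitz function on $\cC$, and
\begin{equation}\label{mass}
\sum_{\gamma\in C}\mu_\gamma(p)\le\delta(1,p)<\infty .
\end{equation}

The marks are the charts $\kappa[q]a^l$. By \eqref{comb} they have two properties.
\begin{enumerate}
\item[(M1)] Every node of $\kappa[q]$ other than the $\kappa[q0^j]$ with $0\le j\le l$ is a node of $\kappa[q]a^l$.
\item[(M2)] For $l\geq1$, the right child of $\kappa[q]a^l$ is a node of $\kappa[q]a^{l'}$ for all $l'\ge l$. An element of $G$ with this node has none of the nodes $\kappa[q0],\dots,\kappa[q0^l]$.
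\end{enumerate}
The last assertion holds because the piece $[q]\setminus[q0^{l+1}]$ overlaps each of these cylinders, and neither set contains the other.

\begin{lemma}\label{mark}
Let $Y$ be a paracompact space of finite covering dimension, $f\colon Y\to\cC$ a continuous map, $\eps\colon\cC\to(0,\infty)$ a $1$-Lipschitz function, and $\gamma\in C$. Then there is a continuous $f'\colon Y\to\cC$ such that, for all $y\in Y$,
\[
\delta(f(y),f'(y))\le\eps(f(y))\qquad\text{and}\qquad \mu_\gamma(f'(y))\ge\eps(f(y))/3 .
\]
\end{lemma}

\begin{proof}
Let $\dim Y\le m$ and $\eta=1/(100(m+1))$. Choose a locally finite open cover of $Y$, with nerve $K$ of dimension at most $m$, such that $\delta(f(y),f(y'))\le\eta\,\eps(f(y))$ whenever $y$ and $y'$ lie in a common member. Pick $p_O\in f(O)$ for each member $O$. For each simplex $\tau$ of $K$, put $\eps_\tau=\eps(p_O)$ for one of its vertices $O$. The following choices of words and group elements are made for each index $i$, which we suppress.

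We first choose places for the marks. The element $p_O$ has $O(s)$ nodes which are not standard, so it has a standard node $\kappa[u_O]$ of depth $O(\log s)$. For each simplex $\tau$ we choose a word $q_\tau=u_O\,e\,\gamma_i\,1$, by induction on the dimension. Here $O$ is a vertex of $\tau$ for which $u_O$ is shortest. The word $e$ has length $m+1$ and is chosen so that $[u_Oe]$ misses $[q_{\tau'}]$ for every proper face $\tau'$ of $\tau$. This is possible because there are fewer than $2^{m+1}$ such faces and each $q_{\tau'}$ is longer than $u_Oe$. Thus the cylinders $[q_\tau]$ along a chain of faces are pairwise disjoint. Moreover, $\kappa[q_\tau]$ is a node of depth $o(s)$ of $p_O$ for some vertex $O$ of $\tau$.

Let $\lambda_\tau$ be the barycentric coordinates of the barycentric subdivision of $K$. Subdivide further, to a complex $K''$ on whose simplices each $\lambda_\tau$ varies by at most $\eta$. For a vertex $w$ of $K''$, put
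\[
l_\tau(w)=\lfloor\lambda_\tau(w)\,\eps_\tau\, s/2\rfloor,
\]
and choose a vertex $O(w)$ of the smallest simplex of $K$ containing $w$. Consider the marks $\kappa[q_\tau]a^{l_\tau(w)}$ for all $\tau$ with $\lambda_\tau(w)>0$, together with the maximal nodes of $p_{O(w)}$ whose pieces miss these cylinders. They form a forest, which we merge in any way into an element $g_w\in G$. The count below shows in particular that $g_w$ is admissible. Apply Corollary~\ref{carrier} to $K''$ with $x_w=g_w$, and let $f'$ be the composition with a canonical map $Y\to K$.

Fix $y\in Y$ and write $\eps=\eps(f(y))$. Let $\tau(y)$ be the simplex formed by the members of the cover containing $y$. For its vertices $O$, the points $p_O$ are within $\eta\eps$ of $f(y)$. So $|\eps_\tau-\eps|\le\eta\eps$ for its faces $\tau$. The image of $y$ lies in a simplex $\sigma$ of $K''$, contained in the barycentric simplex of a chain of faces of $\tau(y)$. For $\tau$ in this chain, let $l_\tau^-$ and $l_\tau^+$ be the minimum and maximum of $l_\tau(w)$ over the vertices of $\sigma$. The chain has at most $m+1$ terms, so
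\[
\lim_\omega\frac1s\sum_\tau l_\tau^-\ge0.49\,\eps
\qquad\text{and}\qquad
\lim_\omega\frac1s\sum_\tau l_\tau^+\le0.52\,\eps .
\]

The point $f'(y)$ has a representative whose terms have all the common nodes of the $g_w$, $w\in\sigma$. By (M2), these terms lack $l_\tau^-$ standard nodes of color $\gamma_i$ inside each $[q_\tau]$. Hence $\mu_\gamma(f'(y))\ge0.49\,\eps$.

For the distance, let $p=p_O$ for a vertex $O$ of $\tau(y)$. We count the nodes of $p$ which are not common to all the $g_w$. Such a node is of one of three kinds.
\begin{itemize}
\item It is not a node of $p_{O'}$ for some vertex $O'$ of $\tau(y)$. There are at most $2(m+1)\eta\eps s+o(s)$ of these.
\item It is a node of all the $p_{O'}$, and its piece properly contains one of the $[q_\tau]$. It is then an ancestor of a node of depth $o(s)$ in one of the $p_{O'}$. There are $o(s)$ of these.
\item It is a node of all the $p_{O'}$ and of one of the $\kappa[q_\tau]$. By (M1), there are at most $\sum_\tau(l_\tau^++1)$ of these.
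\end{itemize}
So $\delta(f'(y),p)\le0.54\,\eps$, and $\delta(f'(y),f(y))\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hilbert}]
By Proposition~\ref{ar}, it remains to check (a) and (b) of Theorem~\ref{torunczyk}. Given an open cover of $\cC$, choose a positive $1$-Lipschitz function $\eps$ such that the closed ball of radius $\eps(p)$ about each point $p$ lies in a member of the cover. The maps $f'$ of Lemma~\ref{mark} are then as close to $f$ as required.

For $z\in\cC$, let $B_z$ be the ball of radius $\eps(z)/20$ about $z$. Suppose $f'$ is made with the color $\gamma$ and $f'(y)\in B_z$. Then $\eps(z)\le2\eps(f(y))+\eps(z)/20$, and therefore
\begin{equation}\label{seen}
\mu_\gamma(z)\geq\frac{\eps(f(y))}3-\frac{\eps(z)}{20}>\frac{\eps(z)}{10}.
\end{equation}

For (b), mark the given maps with pairwise distinct colors. By \eqref{seen} and \eqref{mass}, each $B_z$ meets only finitely many of the images.

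For (a), index the maps by the ordinals $\alpha<\cont$ and mark them in turn. The image of each marked map is compact, hence separable. By \eqref{mass} and continuity, all but countably many of the functions $\mu_\gamma$ vanish on it. So at stage $\alpha$ we can use a color $\gamma$ for which $\mu_\gamma$ vanishes on all earlier images. If $B_z$ met one of those, we would have $\mu_\gamma(z)\le\eps(z)/20$. By \eqref{seen}, it could not then meet the image at stage $\alpha$. So the images form a discrete family, and the theorem is proved for $F$ and $T$.

For $F_n$ we use words in $n$ letters, so that a chart has $n$ children. The one-sided count $\delta$ is again equivalent to the word metric \cite{bcs}. Apart from constants, two steps change. In Lemma~\ref{contract}, we let $\beta_J(y)$ be a list of fewer than $n$ charts. It is obtained by concatenating the lists of the two halves of $J$ and, if there are at least $n$ entries, merging the first $n$. The number of members of a forest is congruent to $1$ modulo $n-1$, so the last list has a single entry. Each block still creates at most one node, and \eqref{modulus} follows as before. For the marks, we let $a$ be the element with
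\[
Aa=A_{00}*\cdots*A_{0(n-2)}*\bigl(A_{0(n-1)}*A_1*\cdots*A_{n-1}\bigr).
\]
Then (M1) and (M2) hold with the last child in place of the right child. The rest of the proof is unchanged.
\end{proof}

A cone of a direct product is the product of cones of the factors, so we obtain the following.

\begin{corol}
The asymptotic cones of $T$ and of the groups $F_n^k\times\Z^l$, for $n\ge2$, $k\geq1$ and $l\ge0$, are all homeomorphic to one another, whatever ultrafilters and scaling sequences are used.
\end{corol}

\end{document}
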